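\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbf{H}}
\newcommand{\II}{\mathbf{I}}
\newcommand{\hh}{\mathbf{h}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}

\title{An explicit bound for $\zeta(1/2+it)$ with exponent $3/20$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Bombieri--Iwaniec method, exponential sums, entropy, explicit sub-Weyl bound, Riemann zeta function.}
\subjclass[2020]{Primary 11L07, 11M06}

\begin{document}

\begin{abstract}
We show that $|\zeta(1/2+it)|\le t^{3/20}\exp((\log t)^{2/3})$ for every $t\ge3$. The exponent improves on the value $27/164$ in the explicit bound of Patel and Yang, and also on the value $13/84$ in the non-explicit bound of Bourgain. The proof uses no decoupling. Its main ingredient is an entropy inequality for Taylor coefficients, which we apply to the second spacing problem of the Bombieri--Iwaniec method.
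\end{abstract}

\maketitle

\section{Introduction}
According to the Lindel\"of Hypothesis, the estimate $\zeta(1/2+it)\ll_\epsilon t^{\theta+\epsilon}$ should hold with $\theta=0$. The methods of Weyl and van der Corput give $\theta=1/6$ and slightly smaller values. Bombieri and Iwaniec \cite{BI} introduced a different method and obtained $\theta=9/56$. Its later refinements include $\theta=32/205$, due to Huxley \cite{Hux05}, and $\theta=13/84=0.1547\ldots$, due to Bourgain \cite{Bou}, which is the smallest published exponent that we know of.

Estimates in which every constant is specified have so far come from van der Corput's method. Hiary, Patel and Yang \cite{HPY} proved
\begin{equation}\label{hpy}
|\zeta(1/2+it)|\le0.618\,t^{1/6}\log t,\qquad t\ge3;
\end{equation}
a version with the constant $0.566$ for $t\ge8.97\cdot10^{17}$ is quoted in \cite{PT}. Below the Weyl exponent, Patel and Yang \cite{PY} used the exponent pair $ABA^3B(0,1)$ to prove
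\begin{equation}\label{py}
|\zeta(1/2+it)|\le66.7\,t^{27/164},\qquad t\ge3,
\end{equation}
where $27/164=0.1646\ldots$. The purpose of this article is to lower the exponent in \eqref{py}.

\begin{theorem}\label{main}
For every $t\ge3$,
\[
|\zeta(1/2+it)|\le t^{3/20}\exp\big((\log t)^{2/3}\big).
\]
\end{theorem}

Since $L^{2/3}-\epsilon L\le4/(27\epsilon^2)$ for $L>0$, it follows that
\[
|\zeta(1/2+it)|\le\exp\Big(\frac4{27\epsilon^2}\Big)\,t^{3/20+\epsilon},\qquad t\ge3,\quad\epsilon>0.
\]
Theorem \ref{main} is sharper than \eqref{py} for $t\ge\exp(3.2\cdot10^5)$, and its right side is smaller than $t^{13/84}$ for $t\ge\exp(10^7)$. The gain is in the order of growth: for $t\le\exp(3.1\cdot10^5)$, one of \eqref{hpy} and \eqref{py} is still the better bound.

\subsection{Approach and short exponential sums}
We cut an exponential sum into short blocks. Up to a constant factor, the largest partial sum over a block depends only on a few Taylor coefficients of the phase, each known to a limited precision. We call these data the \emph{cell} of the block. An elementary mean value shows that there is square-root cancellation on average over all cells. The difficulty is to show that the blocks which really occur are not crowded into a small set of cells. In the Bombieri--Iwaniec method this is the second spacing problem; see \cite{Hux96}. The exponent $3/20$ is the one that an optimal solution of that problem has long been expected to give.

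We do not count the pairs of blocks in a common cell. Instead we show in \S\ref{sec:spacing} that absence of crowding passes from long intervals to short ones, provided that the volume of the cells is kept fixed. On long enough intervals, part of the information in a cell becomes vacuous, and the remaining coincidences can be counted directly. In \S\ref{sec:proof} we apply this principle to the original sum, with three Taylor coefficients, and to its Poisson transform, with four.

\subsection{Explicit tools}
Write $e(x)=\exp(2\pi ix)$, and let $\|x\|$ be the distance from $x$ to the nearest integer. Apart from \eqref{hpy}, we quote the following explicit estimates.

\begin{lemma}[{\cite[Lem.\ 2.1]{Hia}}]\label{rs}
If $t\ge200$, then
\[
|\zeta(1/2+it)|\le2\Big|\sum_{n\le\sqrt{t/(2\pi)}}n^{-1/2+it}\Big|+1.48t^{-1/4}+0.127t^{-3/4}.
\]
\end{lemma}

\begin{lemma}[{\cite[Lem.\ 2.1]{PY}}]\label{poisson}
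Let $f$ be real, with $f'$ continuous and strictly monotonic on $[a,b]$, and let $[\alpha,\beta]$ be the range of $f'$. Then
\[
\Big|\sum_{a<n\le b}e(f(n))-\sum_{\alpha-\frac12<\nu<\beta+\frac12}\int_a^be(f(x)-\nu x)\,dx\Big|\le\frac3\pi\log(\beta-\alpha+2)+4.
\]
\end{lemma}

The case of increasing $f'$ follows from the decreasing case in \cite{PY} by conjugation. We also use the first and second derivative tests (cf.\ \cite[Ch.\ IV]{Tit} and \cite[\S2]{PY}): if $f'$ is monotonic, then
\begin{equation}\label{tests}
\Big|\int_a^be(f(x))\,dx\Big|\le\min\Big\{\frac1{\pi\inf|f'|},\ \frac4{\inf|f''|^{1/2}}\Big\}.
\end{equation}

\subsection{Sources of improvement}
The first source of improvement over \eqref{py} is the change from exponent pairs to the Bombieri--Iwaniec method. The transformation of cubic sums in Lemma \ref{cubic} and the counting of matrices in Lemma \ref{classsum} are explicit forms of arguments from \cite{BI} and \cite{Hux96}. The count in Lemma \ref{three} is of the kind used by Robert and Sargos \cite{RS} and Heath-Brown \cite{HB}.

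The second source, which takes us below $13/84$, is Lemma \ref{spacing}. The idea of comparing eccentric boxes with cubes by submodularity comes from the multislicing method of B\'enard and He \cite{BH}; see also B\'enard, He and Zhang \cite{BHZ} and Lin \cite{Lin}. The passage from entropy to a moment inequality is the duality studied by Carlen and Cordero-Erausquin \cite{CC}. A related three-dimensional estimate for well-spaced circles was obtained from decoupling by Maldague and Ortiz \cite{MO}. We need an inequality with explicit constants and a moment of order at most six. Sixth moments of quadratic Weyl sums are elementary, so no deep result on the first spacing problem is then required.

\section{An explicit spacing inequality}\label{sec:spacing}
In this section $k\in\{3,4\}$, $s=k(k-1)/2$, and $K\ge2$ is an integer. Vectors are measured in the maximum norm, and integer parts are taken coordinatewise. For a real function $g$ and $\ell,r>0$, put
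\[
T_{x,\ell}g:=\Big(\frac{\ell^\nu g^{(\nu)}(x)}{\nu!}\Big)_{0\le\nu<k},\qquad T_x:=T_{x,1},\qquad Q(g;x,\ell,r):=\lfloor T_{x,\ell}g/r\rfloor.
\]
A finite indexed family of real $C^k$ functions is \emph{rigid} on an interval $I$ of length $\ell$ if every difference $g$ of two members satisfies
\[
\frac{\ell^k|g^{(k)}(y)|}{k!}\le\frac1{6K}\max_{2\le\nu<k}\frac{\ell^\nu|g^{(\nu)}(x)|}{\nu!},\qquad x,y\in I.
\]
Rigidity is preserved by restriction to a subinterval, by affine changes of variable, and by adding linear functions to the members.

Let $\cS_y$ be the matrix which sends $T_0g$ to $T_yg$ for polynomials $g$ of degree less than $k$. It has determinant $1$, and norm at most $6$ if $|y|\le1$. If $g$ is a difference from a family that is rigid on $[0,1]$, Taylor's theorem gives
\begin{equation}\label{taylor}
|T_yg-\cS_{y-x}T_xg|\le K^{-1}|T_xg|,\qquad|T_yg|\le7|T_xg|,\qquad x,y\in[0,1].
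\end{equation}

We write $\HH$, $\II$ and $\hh$ for entropy, mutual information and differential entropy, and use their basic properties freely \cite{CT}. These include Han's inequality: for a random vector $Z$ in $\mathbb R^k$, the entropies of the $k$ vectors obtained by deleting one coordinate have sum at least $(k-1)\hh(Z)$. We also use the following case of Jensen's inequality, for finitely valued $X$ and $w\ge0$:
\begin{equation}\label{gibbs}
\HH(X)+\EE\log w(X)\le\log\sum_xw(x).
\end{equation}

The first lemma compares cells on $k$ subintervals with cells of $k$ different sizes on the whole interval.

\begin{lemma}\label{flags}
Let $p$ be a random member of a family that is rigid on $[0,1]$, and let $r>0$. Let $1\le K'\le K$ and $0\le d_1,\dots,d_k<K'$ be integers. Choose distinct points $y_i\in[d_i/K',(d_i+1)/K']$, and put $\Delta=\prod_{i<j}|y_i-y_j|$,
\[
Y_i=Q(p;d_i/K',1/K',r),\qquad A_j=Q(p;0,1,rK'^j).
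\]
Then, with $\theta_3=2/3$ and $\theta_4=5/6$,
\[
\frac1k\sum_{i=1}^k\HH(Y_i)\ge\frac1k\sum_{j=0}^{k-1}\HH(A_j)+\theta_k\log\Delta-s\log20-k\log8.
\]
\end{lemma}
\begin{proof}
Put $r_j=rK'^j$. As $A_j$ is a function of $A_{j-1}$,
\begin{equation}\label{chain}
\HH(Y_i)\ge\II(Y_i;A_0)=\II(Y_i;A_{k-1})+\sum_{j=1}^{k-1}\II(Y_i;A_{j-1}\mid A_j).
\end{equation}
Let $g$ be the difference of two members with the same $Y_i$. By \eqref{taylor}, used on the subinterval and on $[0,1]$, we have $|g^{(\nu)}(y_i)|/\nu!<7r_\nu$ for $\nu<k$, and $|T_0g|<7r_{k-1}$. Thus $Y_i$ leaves at most $8^k$ possibilities for $A_{k-1}$, and
\begin{equation}\label{top}
\II(Y_i;A_{k-1})\ge\HH(A_{k-1})-k\log8.
\end{equation}

Fix $1\le j<k$. Let $Z$ be the sum of $A_{j-1}$ and an independent uniform vector in $[0,1)^k$, so that $\hh(Z\mid A_j)=\HH(A_{j-1})-\HH(A_j)$. Let $\pi_i$ consist of the first $j$ rows of $\cS_{y_i}$. If the two members above also have the same $A_j$, then $|T_0g|<Kr_{j-1}$, and \eqref{taylor} gives $|\pi_iT_0g|<8r_{j-1}$. Moreover $|Z-T_0p/r_{j-1}|<1$. Given $Y_i$ and $A_j$, the vector $\pi_iZ$ therefore lies in a cube of side $8+12=20$. By the data processing inequality,
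\begin{equation}\label{layer}
\II(Y_i;A_{j-1}\mid A_j)\ge\II(Y_i;\pi_iZ\mid A_j)\ge\hh(\pi_iZ\mid A_j)-j\log20.
\end{equation}
We claim that
\begin{equation}\label{bl}
\sum_{i=1}^k\hh(\pi_iZ\mid A_j)\ge j\,\hh(Z\mid A_j)+c_j\log\Delta,
\end{equation}
where $c_1=c_{k-1}=1$, and $c_2=4/3$ if $k=4$.

For $j=1$ this is subadditivity, since $(\pi_1,\dots,\pi_k)$ is a Vandermonde matrix. For $k=4$ and $j=2$, the matrix $(\pi_i,\pi_{i'})$ has determinant $\pm(y_i-y_{i'})^4$; we apply subadditivity to the six pairs, add, and divide by $3$. For $j=k-1$, write $Z=\sum z_iv_i$, where $v_i$ is the coefficient vector of $(x-y_i)^{k-1}$. The determinant of the $v_i$ has modulus $\Delta'=\Delta\prod_\nu\binom{k-1}\nu\ge\Delta$. Since $\cS_{y_i}v_i$ is the last basis vector, $\pi_iZ$ is the image of $(z_l)_{l\ne i}$ under a linear map of determinant $\pm\Delta'$. By Han's inequality, the left side of \eqref{bl} is at least $(k-1)(\hh(Z\mid A_j)-\log\Delta')+k\log\Delta'$. This proves the claim.

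The lemma follows on summing \eqref{chain} over $i$ and inserting \eqref{top}--\eqref{bl}.
\end{proof}

Next we let the subinterval be random, and allow it to depend on $p$.

\begin{lemma}\label{step}
Let $p$ be as in Lemma \ref{flags}, and let $d\in\{0,\dots,K-1\}$ be random, with any joint distribution. Put $D=\log K-\HH(d\mid p)$. Then, for $r>0$,
\[
\HH\big(d,Q(p;d/K,1/K,r)\big)-\log K\ge\frac1k\sum_{j=0}^{k-1}\HH\big(Q(p;0,1,rK^j)\big)-sD-10s.
\]
\end{lemma}
\begin{proof}
Write $Y(d)=Q(p;d/K,1/K,r)$ and $A_j=Q(p;0,1,rK^j)$. First consider fixed digits $\dd=(d_1,\dots,d_k)$. Put
\[
y_i=\frac{d_i+(i-1)/4}K,\quad x_*=\frac{\min d_i}K,\quad K'=\max d_i-\min d_i+1,\quad\sigma=\frac{K'}K,
\]
and $\Delta=\prod_{i<j}|y_i-y_j|$. Apply Lemma \ref{flags} on $[x_*,x_*+\sigma]$. After rescaling, $\Delta$ is replaced by $\Delta/\sigma^s$, and the cells on the right are $A_j'=Q(p;x_*,\sigma,rK'^j)$.

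Given $A_j'$, the $\nu$th coordinate of $T_{x_*}p$ lies in a half-open interval of length $rK^j\sigma^{j-\nu}$. Hence $T_{x_*}p$ lies in one of at most $\prod_{\nu>j}2\sigma^{j-\nu}$ half-open cubes of side $rK^j$. By \eqref{taylor}, each cube allows at most $8^k$ values of $A_j$. This bounds $\HH(A_j)-\HH(A_j')$, and we obtain
\begin{equation}\label{fixed}
\frac1k\sum_i\HH(Y(d_i))-\frac1k\sum_j\HH(A_j)\ge
\begin{cases}\frac23\log(\Delta/\sigma)-22.5,&k=3,\\[2pt]\frac56\log\Delta-\frac52\log\sigma-36,&k=4.\end{cases}
\end{equation}

Let $\gamma_1,\dots,\gamma_{k-1}$ be the gaps between the $y_i$, taken in increasing order of position, and let $\gamma$ be their sum. Then $\gamma\ge1/(2K)$ and $\sigma\le\gamma+7/(4K)\le5\gamma$. For $k=3$ we have $\Delta/\gamma=\gamma_1\gamma_2$. For $k=4$ we have
\[
\Delta/\gamma=\gamma_1\gamma_2\gamma_3(\gamma_1+\gamma_2)(\gamma_2+\gamma_3)\ge(\gamma_1\gamma_2\gamma_3)^{5/3},
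\]
and also $\frac56\log\Delta-\frac52\log\sigma\ge\frac14\log\Delta+\frac7{12}\log(\Delta/\sigma)$. Put $\Gamma=\prod\gamma_i^{-b}$, where $b=2/3$ if $k=3$ and $b=35/36$ if $k=4$. The right side of \eqref{fixed} is then at least $-\log\Gamma-C$, where
\[
C=24\quad(k=3),\qquad C=37+\tfrac14\log(1/\Delta)\quad(k=4).
\]
We shall use the bound
\begin{equation}\label{gapsum}
\sum_{0\le n<K}\Big(\frac{n+1/4}K\Big)^{-\beta}\le K\Big(4+\frac1{1-\beta}\Big),\qquad0<\beta<1.
\end{equation}
Once $d_1$ and the ordering of the $y_i$ are fixed, the gaps determine $\dd$, and each gap lies in a fixed non-zero class modulo $1/K$. So for each $d_1$,
\begin{equation}\label{gammasum}
\sum_{d_2,\dots,d_k}\Gamma\le C'K^{k-1},\qquad C'=\begin{cases}6\cdot7^2,&k=3,\\24\cdot40^3,&k=4.\end{cases}
\end{equation}

Now let $d_1,\dots,d_k$ be conditionally independent given $p$, each with the conditional distribution of $d$. Apply \eqref{fixed} to the distribution of $p$ given $\dd$, and average over $\dd$. We have
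\[
\HH(Y(d)\mid d)\ge\HH(Y(d_i)\mid\dd),\qquad\HH(A_j\mid\dd)\ge\HH(A_j)-\II(p;\dd),
\]
\[
\II(p;\dd)=\HH(d)+\HH(d_2,\dots,d_k\mid d_1)-k(\log K-D).
\]
By \eqref{gibbs} and \eqref{gammasum}, $\HH(d_2,\dots,d_k\mid d_1)+\EE\log\Gamma\le\log(C'K^{k-1})$. Altogether,
\[
\HH(d,Y(d))-\log K\ge\frac1k\sum_j\HH(A_j)-kD-\log C'-\EE C.
\]
For $k=3$ this is enough, as $24+\log294<30$. For $k=4$, we condition on $(p,d_j)$ and use \eqref{gibbs} and \eqref{gapsum} to get
\[
\log K-D+\tfrac34\EE\log(1/|y_i-y_j|)\le\log(16K),\qquad i\ne j.
\]
Thus $\EE C\le37+2\log16+2D$, and $37+2\log16+\log C'<60$.
\end{proof}

When this lemma is iterated, the logarithm of the volume of the cells performs a random walk with mean zero. This is the reason that no power of $J$ need be lost in the next result, once $K$ is chosen suitably. Define
\[
\Lambda_k(n):=\exp\Big(10sn+\tfrac12\sqrt{v_kn}\,\log K+5\Big),\qquad v_3=6,\quad v_4=20.
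\]

\begin{lemma}\label{finite}
Let $J=K^n$ with $n\ge0$, let $r>0$, and put $r_0=rJ^{(k-1)/2}$. Let $\mathcal F$ be rigid on $[0,1]$, and suppose that the cells $Q(p;0,1,r_0)$, $p\in\mathcal F$, are distinct. For functions $w_j:\mathbb Z^k\to[0,\infty)$, put
\[
F(p)=\frac1J\sum_{0\le j<J}w_j\big(Q(p;j/J,1/J,r)\big).
\]
Then
\[
\sum_{p\in\mathcal F}F(p)^s\le\frac{\Lambda_k(n)}J\sum_{0\le j<J}\ \sum_{\cc\in\mathbb Z^k}w_j(\cc)^s.
\]
\end{lemma}
\begin{proof}
Let $\Sigma$ be the left side, which we may take to be positive. Choose $p$ with probability $F(p)^s/\Sigma$. Then choose $j$ with probability $w_j(\cc)/(JF(p))$, where $\cc=Q(p;j/J,1/J,r)$. With $D=\log J-\HH(j\mid p)$, these choices give
\begin{equation}\label{dual}
\log\Sigma=\HH(p)+s\,\EE\log F(p)=\HH(p)+s\,\EE\log w_j(\cc)-sD.
\end{equation}
For $0\le l\le n$ and real $u$, put $x_l=K^{-l}\lfloor jK^{l-n}\rfloor$ and
\[
E_l(u)=\HH\Big(x_l,\ Q\big(p;x_l,K^{-l},r_0e^{u/k}K^{-l(k-1)/2}\big)\Big)-l\log K+u.
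\]
The numbers $u_i=k\big(i-\frac{k-1}2\big)\log K$, $0\le i<k$, have mean $0$ and variance $v_k(\log K)^2$. Condition on $x_l$, and apply Lemma \ref{step} on $[x_l,x_l+K^{-l}]$ to the next base-$K$ digit of $j$. This gives
\[
E_{l+1}(u)\ge\frac1k\sum_{i=0}^{k-1}E_l(u+u_i)-sD_l-10s,
\]
where $D_l=\log K-\HH(x_{l+1}\mid x_l,p)$. By the chain rule, $\sum_lD_l=D$.

A cube of side $r_0e^{u/k}$ meets at most $3^k\max(1,e^u)$ cubes of the grid of side $r_0$. The hypothesis on $\mathcal F$ therefore gives $E_0(u)\ge\HH(p)-5+\min(0,u)$. If $X$ is a sum of $n$ independent uniform choices among the $u_i$, then
\[
\EE\min(0,X)=-\tfrac12\EE|X|\ge-\tfrac12\sqrt{v_kn}\,\log K.
\]
Consequently
\[
\HH(j,\cc)-\log J=E_n(0)\ge\HH(p)-sD-\log\Lambda_k(n).
\]
Insert this in \eqref{dual}, and apply \eqref{gibbs} to $(j,\cc)$ with the weight $w_j(\cc)^s$.
\end{proof}

In our application $g$ is the derivative of a phase, so it matters only modulo the functions $n_1+2n_2x$ with $n_1,n_2\in\mathbb Z$. Given positive integers $N$ and $P$, define the \emph{reduced cell} $[g]_x$ to be $Q(g;x,N,1/P)$ with its first coordinate taken modulo $P$ and its second modulo $2PN$.

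\begin{lemma}[Spacing inequality]\label{spacing}
Let $J=K^n$, and let $g_1,\dots,g_X$ be rigid on $[0,JN]$. Let $\mm_i$ be the number of triples of integers $(i',n_1,n_2)$, $1\le i'\le X$, with
\begin{equation}\label{near}
\big|T_{0,JN}(g_i-g_{i'}-n_1-2n_2x)\big|<J^{(k-1)/2}/P.
\end{equation}
Then, for any function $w\ge0$ on the reduced cells,
\[
\sum_{i=1}^X\frac{F_i^s}{\mm_i}\le\Lambda_k(n)\sum_\cc w(\cc)^s,\qquad F_i:=\frac1J\sum_{0\le j<J}w([g_i]_{jN}).
\]
\end{lemma}
\begin{proof}
Let $B$ be a large integer. Group the functions $g_i+n_1+2n_2x$, with $1\le n_1,n_2\le B$, according to their cells $Q(\,\cdot\,;0,JN,J^{(k-1)/2}/P)$. A group with a member of index $i$ has at most $\mm_i$ members. Select from each group a member for which $F_i$ is largest. The sum of $F_i^s$ over the selected members is at least $B^2\sum_iF_i^s/\mm_i$.

Rescale to $[0,1]$ and apply Lemma \ref{finite} to the selected members, with $r=1/P$. We take $w_j$ to be the lift of $w$ on the cells that occur at the point $jN$, and $0$ on other cells. Adding $n_1+2n_2x$ to $g$ moves the first two coordinates of $Q(g;jN,N,1/P)$ by $P(n_1+2jNn_2)$ and $2PNn_2$. The lifts of a reduced cell are thus parametrised by $(n_1,n_2)\in\mathbb Z^2$. Those which occur form a union of at most $X$ translates of $[1,B]^2$, by vectors independent of $B$, so they number at most $B^2+O(B)$. Divide by $B^2$ and let $B\to\infty$.
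\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}
We assume that $L:=\log t\ge2\cdot10^5$, leaving smaller $t$ to the end of \S\ref{sec:comp}. Put
\[
\tau:=\frac t{2\pi},\qquad K:=\big\lceil\exp(3L^{1/3})\big\rceil,\qquad\Lambda:=\exp(2L^{2/3}).
\]
Then $L^{1/3}>58.4$, and we use without further comment the inequalities
\[
\log K\le3.001L^{1/3},\qquad L^{14}\le K,\qquad K^{1000}\le\tau.
\]
We also have
\begin{equation}\label{loss}
\Lambda_3(n)\le\Lambda\ \text{ if }K^n\le K^2\tau^{1/10},\qquad\Lambda_4(n)\le\Lambda\ \text{ if }K^n\le K\tau^{1/20}.
\end{equation}
Indeed $n\le0.034L^{2/3}$ in the first case and $n\le0.017L^{2/3}$ in the second, so that $\log\Lambda_k(n)\le(1.02+0.88)L^{2/3}+5$ in both.

Let $\tau^{3/10}\le M\le\tau^{1/2}$ and $M<M'\le2M$, and write
\[
S:=\sum_{M<n\le M'}n^{it},\qquad\mu:=\frac\tau{M^3},\qquad\lambda:=\frac\tau{M^4}.
\]
For any positive integer $N$, averaging over shifts gives
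\begin{equation}\label{shift}
|S|\le\frac1N\sum_{M<m\le2M}V(m)+2N,\qquad V(m):=\Big|\sum_{0<n\le N}(m+n)^{it}\Big|.
\end{equation}
We treat the ranges of $M$ separated by $\tau^{2/5}$ and $\tau^{7/16}$ differently. In all three, cancellation comes from the following mean value.

\begin{lemma}\label{sixth}
Let $k\in\{3,4\}$ and $P=N\le\tau^{1/2}$. Let $\Phi_1,\Phi_2,\dots$ be real functions whose derivatives are rigid on $[0,N]$. Suppose that the reduced cells $[\Phi_i']_0$ are distinct, and differ only in their first two coordinates. Then
\[
\sum_i\max_I\Big|\sum_{n\in I}e(\Phi_i(n))\Big|^6\le L^{10}N^6,
\]
where $I$ runs over the subintervals of $(0,N]$.
\end{lemma}
\begin{proof}
Let $\Psi(x)=\Phi_1(x)-\Phi_1'(0)x-\frac12\Phi_1''(0)x^2$ and
\[
G(\beta)=\max_I\Big|\sum_{n\in I}e\big(\beta_1n+\beta_2n^2+\Psi(n)\big)\Big|.
\]
The points $(\Phi_i'(0),\frac12\Phi_i''(0))$ lie in rectangles with sides $1/N$ and $1/(2N^2)$ which are disjoint modulo $1$. For $\beta$ in the $i$th rectangle, rigidity and Taylor's theorem show that $\Phi_i-\beta_1x-\beta_2x^2-\Psi$ has derivative at most $5/N$ in modulus. By partial summation, the $i$th maximum is at most $(1+10\pi)G(\beta)$. The sum in question is therefore at most $33^6\cdot2N^3\int_{[0,1]^2}G^6$.

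Completing the sum over $I$ and using Minkowski's inequality, we get $\int G^6\le(1+\log N)^6Z$, where $Z$ counts the solutions of
\[
n_1^j+n_2^j+n_3^j=n_4^j+n_5^j+n_6^j\quad(j=1,2),\qquad1\le n_i\le N.
\]
A solution is determined by $n_4$ and $(a,b,c,d)=(n_1-n_4,\,n_2-n_4,\,n_5-n_3,\,n_6-n_3)$, and it satisfies $ab=cd$. At most $16N^2$ quadruples have $ab=0$. If we sort the others by the height $w$ of the fraction $a/c$, they number at most $8\sum_{w\le N}2w(N/w)^2$. Hence $Z\le32LN^3$, and $64\cdot33^6\le L^3$.
\end{proof}

\subsection{Applying the spacing inequality to the original sum}
Let $g_m(x)=\tau/(m+x)$, which is the derivative of the phase in $V(m)$. The first three Taylor coefficients of that phase are
\[
\alpha_1=\frac\tau m,\qquad\alpha_2=-\frac\tau{2m^2},\qquad\alpha_3=\frac\tau{3m^3}.
\]
Take $k=3$ and put $\delta=1/(PN)$. The reduced cell $[g_m]_0$, which we call the cell of $m$, specifies a box with sides $\delta N$, $\delta/2$, $\delta/(3N)$ containing the point $(\alpha_1\bmod1,\ \alpha_2\bmod1,\ \alpha_3)$.

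\begin{lemma}\label{three}
Let $M\le\tau^{7/16}$ and $\ell_0=\min(\lambda^{-1/3},M\lambda^{1/3})$. Suppose that $N\le\ell_0\le2\tau^{1/10}N$ and $\delta\le\lambda^{1/3}$. For any function $G\ge0$, there is a set $\cM$ of integers in $(M,2M]$ with distinct cells such that
\[
\Big(\sum_{M<m\le2M}G(m)\Big)^3\le KL^3\Lambda M^2\sum_{m\in\cM}G(m)^3.
\]
\end{lemma}
\begin{proof}
Let $J$ be the least power of $K$ with $\ell:=JN\ge100\ell_0$. Then $J\le K^2\tau^{1/10}$, $\delta\ell\le100K$, and $\ell/M\le100K\tau^{-1/15}\le K^{-3}$. Consider the $g_m$ with $M-\ell<m\le2M$. If $g=g_m-g_{m+d}$, then on $[0,\ell]$
\[
|g'''|/6\le128\tau|d|M^{-5},\qquad|g''|/2\ge\tau|d|M^{-4}/27.
\]
The family is therefore rigid on $[0,\ell]$.

We claim that $\sum_m\mm_m\le KL^2M$. For the pair $m,m+d$, condition \eqref{near} implies
\[
|E_1(m)-n_1|<\delta\ell,\qquad|E_2(m)+2n_2|<\delta,\qquad|d|<6\delta/(\lambda\ell),
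\]
where $E_j(m)=\tau m^{-j}-\tau(m+d)^{-j}$. Each pair allows at most $201K$ values of $n_1$, and the terms with $d=0$ contribute at most $402KM$. By symmetry we may count those with $d>0$ and double the result. For these,
\[
0<E_1\le4\mu Md,\qquad\mu d/4\le E_2=-E_1'\le16\mu d,\qquad-E_2'\ge3\lambda d/8.
\]

Suppose that $M\le\tau^{2/5}$, so that $\ell_0=\lambda^{-1/3}$ and $\lambda^{-2/3}\le M$. For each $d$ there are at most $8\mu d+2$ values of $n_2$. Since $\lambda d\le\delta$, each of them allows at most $7\delta/(\lambda d)$ values of $m$. The contribution is at most
\[
402K\sum_{d<0.06\lambda^{-1/3}}\Big(56\delta M+\frac{14\delta}{\lambda d}\Big)\le402K(4M+14LM).
\]

Suppose instead that $M>\tau^{2/5}$, so that $\ell_0=M\lambda^{1/3}$. Then $d<0.06/\mu$ and $E_2<1$. This forces $n_2=0$, and hence $d<4\delta/\mu$. As $\mu M\ge\tau^{1/8}$, there are at most $5\mu Md$ values of $n_1$ for each $d$. Each of them allows at most $9\delta\ell/(\mu d)$ values of $m$. The contribution is at most $360M\delta^2\ell/\mu\le36000KM$. This proves the claim.

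Let $w(\cc)$ be the largest $G(m)$ among the $m\in(M,2M]$ with cell $\cc$, or $0$ if there are none. Form $\cM$ from one maximiser for each cell that occurs. Since $[g_m]_{jN}=[g_{m+jN}]_0$, we have $\sum G(m)\le\sum F_m$ in the notation of Lemma \ref{spacing}. By H\"older's inequality,
\[
\Big(\sum F_m\Big)^3\le2M\cdot\sum\mm_m\cdot\sum F_m^3/\mm_m,
\]
and the result follows from Lemma \ref{spacing} and \eqref{loss}.
\end{proof}

\begin{lemma}\label{short}
If $\tau^{3/10}\le M\le\tau^{2/5}$, then
\[
|S|\le K\Lambda^{1/6}M^{2/3}\tau^{1/12}\le K\Lambda^{1/6}M^{1/2}\tau^{3/20}.
\]
\end{lemma}
\begin{proof}
Apply Lemma \ref{three} with $N=P=\lceil\lambda^{-1/6}\rceil$ and $G=V^2$. We have $\mu N^3\ge1$, so the last coordinate of a cell takes at most $2\mu N^3$ values. For each value we may use Lemma \ref{sixth}, since the $g_m$ are rigid on $[0,N]$ by the preceding proof. Thus
\[
\sum_{m\in\cM}V(m)^6\le2L^{10}\mu N^9\le128L^{10}MN^3.
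\]
By Cauchy's inequality, $(\sum V(m))^6\le1024KL^{13}\Lambda M^6N^3\le K^2\Lambda M^6N^3$. Insert this in \eqref{shift}, noting that $MN^{-1/2}\le M^{2/3}\tau^{1/12}$ and $N\le M^{2/3}$.
\end{proof}

\subsection{Applying Poisson summation}
From here until \S\ref{sec:comp}, let $\tau^{2/5}\le M\le\tau^{1/2}$, and put
\[
N:=\big\lfloor\min(M^{7/3}\tau^{-5/6},\,M\tau^{-1/4})\big\rfloor.
\]
The two entries are equal at $M=\tau^{7/16}$. Define also
\[
H:=(\mu N^3)^{1/2},\quad R:=N/H=(\mu N)^{-1/2},\quad J_0:=N\tau^{3/10}/M,\quad\rho:=J_0^{5/2}.
\]
Direct substitution gives $\lambda N^4\le1$ and
\begin{equation}\label{sizes}
\tfrac12\le J_0\le\tau^{1/20},\quad\tfrac12\tau^{1/20}\le H\le\tau^{1/8},\quad R\ge\tau^{1/20},\quad\rho\le H,\quad\frac{H^6}{J_0^{10}}=\frac MN.
\end{equation}
For $M<m\le2M$ we have $\mu/24\le\alpha_3\le\mu/3$. A reduced fraction $a/q$ is \emph{admissible} for $m$ if $q$ is odd and
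\[
\xi:=\frac{\alpha_2-a/q}{3\alpha_3}\in[N,2N].
\]
Let $u$ run over the powers of $2$ in $[1,H]$, and write $U=uR$ and $Y=uH$. Thus $U\le N$ and $Y=\mu UN^2$. Place $m$ in the class $\cC_u$ if $u$ is the least value for which $m$ has an admissible fraction with $U<q\le3U$, and fix one such fraction.

\begin{lemma}\label{classes}
We have $|\cC_u|\le LM/u^2$. At most $LM/H^2$ integers in $(M,2M]$ belong to no class.
\end{lemma}
\begin{proof}
It suffices to show that, for each $u$, at most $2176M/u^2$ integers $m$ have no admissible fraction with $U<q\le3U$. Put $\beta(m)=\alpha_2-\frac92\alpha_3N$. Every reduced fraction with odd denominator that lies within $1/(16R^2)$ of $\beta(m)$ is admissible.

Choose a reduced fraction $a_0/q_0$ with $q_0\le U$ and $|\beta(m)-a_0/q_0|\le1/(q_0U)$. The equation $aq_0-a_0q=1$ has two solutions with $U<q\le U+2q_0$, and $q$ is odd in at least one of them. As $|\beta(m)-a/q|\le2/(q_0U)$, this solution is admissible unless $q_0<32R^2/U$.

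Now $-\mu M\le\beta\le0$, $\beta'\ge\mu/8$ and $\mu M\ge1$. For each $q_0<32R^2/U$ there are thus at most $4q_0\mu M$ values of $a_0$. Each serves at most $1+16/(\mu q_0U)\le17/(\mu q_0U)$ integers $m$. The total is at most $(32R^2/U)(68M/U)=2176M/u^2$.
\end{proof}

For $m\in\cC_u$, let $\bar a$ be an inverse of $4a$ modulo $q$, and put
\[
\eta:=\alpha_1-3\alpha_3\xi^2,\qquad c:=\frac2{\sqrt{27\alpha_3q^3}},\qquad\Phi_m(h):=\frac{\xi h-\bar ah^2}q-c(h-q\eta)^{3/2},
\]
\[
W(m):=6\Big(\frac NY\Big)^{1/2}\max_I\Big|\sum_{h\in I}e(\Phi_m(h))\Big|,
\]
where $I$ runs over the subintervals of $[q\eta+Y/8,\ q\eta+27Y]$.

\begin{lemma}\label{cubic}
For $m\in\cC_u$ we have $V(m)\le W(m)+33L\sqrt N$.
\end{lemma}
\begin{proof}
The remainder after the cubic term in the expansion of $\tau\log(m+n)$ is monotonic in $n$, and at most $\lambda N^4/4\le1/4$ in modulus. By partial summation,
\[
V(m)\le3\max_{1\le N'\le N}|\Sigma(N')|,\qquad\Sigma(N')=\sum_{0<n\le N'}e\Big(\frac{an^2}q+\alpha_3(n+\xi)^3+\eta n\Big).
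\]
As $q$ is odd, the evaluation of Gauss sums gives
\[
e(an^2/q)=\omega q^{-1/2}\sum_{b\bmod q}e\big(-(\bar ab^2+bn)/q\big),
\]
where $|\omega|=1$ and $\omega$ is independent of $n$. Apply Lemma \ref{poisson} for each $b$. Up to an error of at most $L\sqrt q$, we find that $\Sigma(N')$ equals
\[
\omega q^{-1/2}\sum_he\big(y\xi-\bar ah^2/q\big)\,\mathcal I(y),\qquad\mathcal I(y)=\int_\xi^{\xi+N'}e(\alpha_3z^3-yz)\,dz.
\]
Here $y=h/q-\eta$ runs over $(y_0-\frac12,y_1+\frac12)$, where $y_0=3\alpha_3\xi^2$ and $y_1=3\alpha_3(\xi+N')^2$.

For $y_0<y<y_1$, put $z_0=(y/3\alpha_3)^{1/2}$ and $\mathcal I_0(y)=(6\alpha_3z_0)^{-1/2}e(\frac18-2\alpha_3z_0^3)$. For other $y$, put $\mathcal I_0(y)=0$. We claim that
\begin{equation}\label{stat}
|\mathcal I(y)-\mathcal I_0(y)|\le\frac1{|y-y_0|}+\frac1{|y-y_1|}+\frac{\mathbf 1_{y_0<y<y_1}}{20\alpha_3N^2}.
\end{equation}
Outside $[y_0,y_1]$ this follows from \eqref{tests}. Inside, substitute $v=(z-z_0)\sqrt{z+2z_0}$. The phase becomes $\alpha_3v^2-2\alpha_3z_0^3$. With $w=\sqrt{3z_0(z+2z_0)}\ge3N$, we have
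\[
\frac{dz}{dv}=\frac1{\sqrt{3z_0}}-v\chi,\qquad\chi=\frac{3z+5z_0}{(z+z_0)\,w\,(2w+3z+3z_0)}.
\]
The function $\chi$ is positive, decreasing in $z$, and at most $5/(18N^2)$. Integration by parts bounds its contribution by $\max\chi/(2\pi\alpha_3)\le1/(20\alpha_3N^2)$. The constant term, integrated over all real $v$, gives $\mathcal I_0(y)$. By \eqref{tests}, the tail beyond an endpoint $z$ is at most $1/(2\pi\alpha_3w|z-z_0|)$. This is less than $1/|y-3\alpha_3z^2|$, because $z+z_0\le6N$. So \eqref{stat} holds.

At most four values of $h$ have $y$ at distance less than $1/q$ from $y_0$ or $y_1$. For these we use $|\mathcal I|\le8R$, from \eqref{tests}, and $|\mathcal I_0|\le2R$. For the others we use \eqref{stat}, noting that $y_1-y_0\le24\alpha_3N^2$ and $1/(\mu N^2)\le R\le q$. This gives $\sum_h|\mathcal I-\mathcal I_0|\le40q+4Lq+3q$. The total error in $\Sigma(N')$ is therefore at most $6L\sqrt q\le11L\sqrt N$.

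In the main term, $2\alpha_3z_0^3=c(h-q\eta)^{3/2}$ and $h-q\eta\in[Y/8,27Y]$. The weight $(6\alpha_3qz_0)^{-1/2}$ decreases with $h$ and is at most $2(N/Y)^{1/2}$. Partial summation completes the proof.
\end{proof}

\subsection{Applying the spacing inequality to the transformed sum}
Fix $u$, and put
\[
\Theta:=K^8L^4,\qquad\varepsilon:=\Theta\rho/H^2.
\]
By \eqref{sizes}, both $\Theta/H$ and $\Theta/R$ are less than $K^{-40}$, and $\varepsilon\le\Theta/H$. A \emph{position} is a pair $(m,b)\in\cC_u\times\mathbb Z$ with $\kappa:=b-q\eta\in[Y/9,27Y]$. We use primes for the quantities attached to a second position $(m',b')$. The two positions are \emph{close} if
\begin{equation}\label{close}
\begin{gathered}
|\log(c/c')|\le\varepsilon,\qquad|\kappa-\kappa'|\le\varepsilon Y,\\
\Big\|\frac{\bar a}q-\frac{\bar a'}{q'}\Big\|\le\frac{\Theta\rho}{Y^2},\qquad\Big\|\frac{\xi-2\bar ab}q-\frac{\xi'-2\bar a'b'}{q'}\Big\|\le\frac{\Theta\rho}Y.
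\end{gathered}
\end{equation}
These are the four coincidence conditions of the Bombieri--Iwaniec method, each relaxed by the factor $\Theta\rho$.

\begin{lemma}\label{four}
Let $\cM\subseteq\cC_u$. For $m\in\cM$, let $\cN(m)$ be the maximum over positions $(m,b)$ of the number of positions $(m',b')$, with $m'\in\cM$, that are close to $(m,b)$. Then
\[
\sum_{m\in\cM}\frac{W(m)^6}{\cN(m)}\le K^{-4}\Lambda u^2(NJ_0)^3\frac MN.
\]
\end{lemma}
\begin{proof}
Let $J$ be the largest power of $K$ not exceeding $2J_0$. Put $N_1=\lfloor Y/(K^2J)\rfloor$ and $\ell=JN_1$. Since $J_0\le H^{2/5}$, we have $N_1\ge1$, and
\[
Y/(2K^2)\le\ell\le Y/K^2,\qquad N_1\le Y/(KJ_0).
\]
We apply Lemma \ref{spacing} with $k=4$, and with $N_1$ in place of both $N$ and $P$. The functions are $g_{m,b}(x)=\Phi_m'(b+x)$, one for each position with $m\in\cM$.

\subsubsection*{Rigidity}
For $0\le x\le\ell$, the quantities $\gamma=cY^{3/2}/H^2$ and $z=(\kappa+x)/Y$ lie in $[1/8,2]$ and $[1/9,28]$ respectively, and
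\begin{equation}\label{gform}
g_{m,b}(x)=\frac{\xi-2\bar a(b+x)}q-\frac{3H^2}{2Y}\gamma z^{1/2}.
\end{equation}
For $\nu=2,3,4$ we have $g_{m,b}^{(\nu)}/\nu!=b_\nu\gamma z^{1/2-\nu}H^2Y^{-\nu-1}$, where $b_2=\frac3{16}$, $b_3=-\frac3{32}$ and $b_4=\frac{15}{256}$. For two positions and a point $x$, let
\[
E=\max_{\nu=2,3}\big|b_\nu\big(\gamma z^{1/2-\nu}-\gamma'z'^{1/2-\nu}\big)\big|.
\]
The terms $|b_\nu|\gamma z^{1/2-\nu}$ here exceed $2\cdot10^{-6}$, so the logarithms of corresponding terms differ by at most $5\cdot10^5E$. Solving for $\log\gamma$ and $\log z$ gives
\begin{equation}\label{recover}
|\log(\gamma/\gamma')|\le2\cdot10^6E,\qquad|z-z'|\le3\cdot10^7E.
\end{equation}
The left sides do not depend on $x$. By the mean-value theorem, it follows that
\begin{equation}\label{powers}
|\gamma z^\theta-\gamma'z'^\theta|\le L^3E,\qquad-7/2\le\theta\le1/2,
\end{equation}
at every point of $[0,\ell]$. For the difference $g$ of the two functions, we thus have
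\begin{equation}\label{compare}
\max_{\nu=2,3}\frac{\ell^\nu|g^{(\nu)}(x)|}{\nu!}\ge\frac{\ell^3H^2}{Y^4}E,\qquad\max_{[0,\ell]}\frac{\ell^4|g^{(4)}|}{4!}\le\frac{\ell^4H^2}{Y^5}L^3E.
\end{equation}
As $L^3\ell/Y\le1/(6K)$, the family is rigid on $[0,\ell]$. The same calculation shows that the functions $g_{m,b}(jN_1+x)$, $0\le j<J$, are together rigid on $[0,N_1]$.

\subsubsection*{Multiplicities}
Suppose that two positions satisfy \eqref{near}, the right side of which is $J^{5/2}/\ell\le6\rho/\ell$. By \eqref{compare} at $x=0$ we have $E\le96K^8\rho/H^2$, so that $L^3E\le96\varepsilon/L$. The first two conditions in \eqref{close} follow from \eqref{recover}. The other two follow from the first two coordinates in \eqref{near}, by \eqref{gform} and \eqref{powers}. Given the two positions, $n_2$ is unique and $n_1$ has at most $1+12\rho/\ell\le25K^2$ values. Hence $\mm_{m,b}\le25K^2\cN(m)$.

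\subsubsection*{The mean value}
Let $w(\cc)$ be the maximum of $|\sum_{h\in I}e(\Phi_m(b+jN_1+h))|$ over intervals $I\subseteq(0,N_1]$ and triples $(m,b,j)$ with $[g_{m,b}]_{jN_1}=\cc$, or $0$ if there is no such triple. Since $(KJ_0)^4\le H^2$, the last two coordinates of the cells that occur take at most
\[
\big(1+11H^2(KJ_0)^{-3}\big)\big(1+46H^2(KJ_0)^{-4}\big)\le564H^4(KJ_0)^{-7}
\]
pairs of values. By Lemma \ref{sixth},
\[
\sum_\cc w(\cc)^6\le564L^{10}H^4(KJ_0)^{-7}N_1^6.
\]

The interval in the definition of $W(m)$ can be cut at the points of any one of the $N_1$ residue classes modulo $N_1$. For every $j<J$, each block of length $N_1$ that meets it begins at $b+jN_1$ for some position $(m,b)$, because $Y/8-\ell\ge Y/9$. Averaging over the residue classes and over $j$ gives
\[
W(m)\le6(N/Y)^{1/2}N_1^{-1}\sum_bF_{m,b},
\]
where the sum has at most $27Y$ terms. By H\"older's inequality, Lemma \ref{spacing} and \eqref{loss},
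\[
\sum_{m\in\cM}\frac{W(m)^6}{\cN(m)}\le25\cdot6^6\cdot27^5\cdot564\;L^{10}K^{-5}\Lambda N^3Y^2H^4J_0^{-7}.
\]
The numerical factor is less than $L^4$, and $Y^2H^4J_0^{-7}=u^2J_0^3M/N$ by \eqref{sizes}.
\end{proof}

It remains to count close positions.

\begin{lemma}\label{classsum}
For each $u$,
\[
\Big(\sum_{m\in\cC_u}W(m)\Big)^6\le K^{31}\Lambda^2u^{-3}M^6(NJ_0)^3.
\]
\end{lemma}
\begin{proof}
We separate two ranges of $M$.

\subsubsection*{Case 1: $M\le\tau^{7/16}$}
Here $N=\lfloor M^{7/3}\tau^{-5/6}\rfloor$. Substitution gives
\[
N\lambda^{1/3}\le1,\quad N\le M\lambda^{1/3}\le2\tau^{1/10}N,\quad\frac\rho{N^2}\le\lambda^{1/3},\quad\frac{\rho R^2}{H^2}\le3.
\]
Take $P=\lceil1/(N\lambda^{1/3})\rceil$, so that $\frac12\lambda^{1/3}\le\delta\le\lambda^{1/3}$ and $\varepsilon\mu\le2\Theta\delta/N$. Apply Lemma \ref{three} with $G=W^2$ on $\cC_u$ and $G=0$ elsewhere. We may assume that the resulting set $\cM$ lies in $\cC_u$.

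Fix $(m,b)$, and consider the positions $(m',b')$ close to it with $m'\in\cM$. Distinct fractions with denominators at most $3U$ are at least $1/(9U^2)$ apart. So $\bar a'/q'$ has at most $1+18\Theta\rho R^2/H^2\le55\Theta$ values modulo $1$. Fix one of them; it determines $q'$ and $a'\bmod q'$. Fix also $b'\bmod q'$, in one of $q'$ ways. By \eqref{close}:
\begin{itemize}
\item $\alpha_3'$ lies in an interval of length $2\varepsilon\mu$;
\item $\eta'=(b'-\kappa')/q'$ lies, modulo $1$, in an interval of length $2\varepsilon\mu N^2$;
\item $\xi'$ lies, modulo $q'$, in an interval of length $6\varepsilon N$.
\end{itemize}
At most $2N/q'+1\le5N/q'$ translates of the last interval meet $[N,2N]$, and we fix one of these. Then $\alpha_1'=\eta'+3\alpha_3'\xi'^2$ and $\alpha_2'=a'/q'+3\alpha_3'\xi'$ lie, modulo $1$, in intervals of lengths $50\varepsilon\mu N^2$ and $18\varepsilon\mu N$. This leaves at most $102\Theta\cdot74\Theta\cdot14\Theta\le L\Theta^3$ cells for $m'$, and each contains at most one member of $\cM$. Finally $b'$ is determined by $m'$ and its residue class, since $2\varepsilon Y<U$. Thus
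\[
\cN(m)\le275L\Theta^4N\le L^{18}K^{32}N.
\]
Lemmas \ref{three} and \ref{four} now give
\[
\Big(\sum_{m\in\cC_u}W(m)^2\Big)^3\le L^{21}K^{29}\Lambda^2u^2M^3(NJ_0)^3.
\]
The assertion follows from Cauchy's inequality and Lemma \ref{classes}.

\subsubsection*{Case 2: $M>\tau^{7/16}$}
Here $N=\lfloor M\tau^{-1/4}\rfloor$. With $X=\tau/M^2$, we have $1\le X\le2H$ and $H^2\le XR^2=M/N\le3H^2$. Take $\cM=\cC_u$, and attach to $m$ the reduced fraction
\[
x=-\frac{4a}q=\frac{2\tau}{m^2}\Big(1+\frac{2\xi}m\Big)\in[X/2,3X].
\]
Since $0<2\xi/m\le4N/M$, each $x$ arises from at most $5N$ integers $m$. Also $c^{-4/3}$ is a fixed multiple of $q^2/m^2$. Close positions therefore satisfy
\begin{equation}\label{two}
\Big\|\frac{\bar a}q-\frac{\bar a'}{q'}\Big\|\le\frac\Theta{u^2H},\qquad\Big|\log\frac{x'q'^2}{xq^2}\Big|\le\frac{2\Theta}H.
\end{equation}
We count the pairs $(x,x')$ which satisfy \eqref{two}.

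Choose representatives $\bar a,\bar a'$ that attain the distance in \eqref{two}. There is a matrix in $SL_2(\mathbb Z)$ with first column $(-4a,q)$ and lower right entry $-\bar a$, and there is a similar matrix for $x'$. Their quotient is a matrix $\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)\in SL_2(\mathbb Z)$ which sends $(-4a,q)$ to $(-4a',q')$, and
\[
|C|=|q\bar a'-q'\bar a|\le C_0:=9\Theta R^2/H.
\]
With $y=q'/q\in[1/3,3]$, we have $D=y-Cx$ and $A=Cx'+1/y$.

If $C=0$, then $q'=q$, and $x'-x$ is an integer of modulus at most $6\Theta X/H\le12\Theta$. There are at most $24U^2X$ choices of $x$, and hence at most $600\Theta u^2M/N$ such pairs.

For a given $C\ne0$, there are at most $7|C|X$ values of $D$. Since $AD\equiv1\pmod C$, each allows at most $7X$ values of $A$, and these determine the matrix. For a given matrix,
\[
\frac{x'q'^2}{xq^2}=G(x):=\frac{(Ax+B)(Cx+D)}x,\qquad\frac{G'(x)}{G(x)}=\frac{2C}{Cx+D}+\frac1x\Big(\frac1{G(x)}-1\Big).
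\]
The function $G$ has at most one turning point in $x>0$. So the conditions $x\ge X/2$, $1/3\le Cx+D\le3$ and $|\log G|\le2\Theta/H$ confine $x$ to at most two intervals. On them $|G'/G|\ge|C|/2$, so each has length at most $8\Theta/(H|C|)$. As $|C|\le C_0$, together they contain at most $162\Theta U^2/(H|C|)$ fractions with denominator at most $3U$. The number of pairs with $C\ne0$ is thus at most
\[
2C_0\cdot49X^2\cdot162\,\Theta U^2/H\le4.3\cdot10^5\,\Theta^2u^2M/N.
\]

Given $(m,b)$ and $m'$, there are at most $1+2\varepsilon Y\le3\Theta u$ values of $b'$. Therefore
\[
\sum_{m\in\cC_u}\cN(m)\le3\Theta u\cdot25N^2\cdot5\cdot10^5\,\Theta^2u^2M/N\le K^{25}u^3MN.
\]
By H\"older's inequality and Lemmas \ref{classes} and \ref{four},
\[
\Big(\sum_{\cC_u}W\Big)^6\le|\cC_u|^4\sum_{\cC_u}\cN\ \sum_{\cC_u}\frac{W^6}\cN\le L^4K^{21}\Lambda u^{-3}M^6(NJ_0)^3.\qedhere
\]
\end{proof}

\subsection{Computations}\label{sec:comp}
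Let $\tau^{2/5}\le M\le\tau^{1/2}$. In \eqref{shift}, use Lemmas \ref{cubic} and \ref{classsum} for the integers in the classes $\cC_u$. For the remaining integers, use $V(m)\le N$ and Lemma \ref{classes}. Since $\sum_uu^{-1/2}<4$, we obtain
\[
|S|\le4K^{31/6}\Lambda^{1/3}M\Big(\frac{J_0}N\Big)^{1/2}+\frac{66LM}{\sqrt N}+\frac{LM}{H^2}+2N.
\]
Here $M(J_0/N)^{1/2}=M^{1/2}\tau^{3/20}$. By \eqref{sizes}, the last three terms have sum at most $100LM^{1/2}\tau^{3/20}$. Together with Lemma \ref{short}, this proves
\begin{equation}\label{all}
|S|\le K^{16/3}\Lambda^{1/3}M^{1/2}\tau^{3/20},\qquad\tau^{3/10}\le M\le\tau^{1/2}.
\end{equation}

The terms with $n\le\tau^{3/10}$ contribute at most $2\tau^{3/20}$ to the sum in Lemma \ref{rs}. The other terms fall into at most $L/3$ dyadic ranges, in each of which we use \eqref{all} and partial summation. It follows that
\[
|\zeta(1/2+it)|\le K^{11/2}\Lambda^{1/3}t^{3/20}\le t^{3/20}\exp\Big(16.51L^{1/3}+\tfrac23L^{2/3}\Big).
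\]
As $16.51/58.4<1/3$, Theorem \ref{main} holds for $L\ge2\cdot10^5$.

For $\log3\le L\le2\cdot10^5$ we use \eqref{hpy}. With $x=L^{1/3}\in[1,58.5]$, it is enough to check that
\[
3\log x\le x^2(1-x/60).
\]
If $x\le15$, the left side is at most $3x^2/(2e)$ and the right side is at least $3x^2/4$. If $15\le x\le58.5$, the left side is less than $13$ and the right side exceeds $85$. This completes the proof of Theorem \ref{main}.

\section{Conclusion and future work}
Theorem \ref{main} remains far from the Lindel\"of Hypothesis, and we have not been able to pass below $3/20$. A heuristic count shows where the method stops. A sum of length $M$ has $M/N$ blocks of length $N$, and after Poisson summation these lie among about $(\mu N^3)^3$ cells. The two numbers agree at $N=M\tau^{-3/10}$. Square-root cancellation in blocks of that length gives $M^{1/2}\tau^{3/20}$, as in \eqref{all}. Longer blocks are too few to fill the cells, so a smaller exponent appears to need information of a different kind from spacing.

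The factor $\exp((\log t)^{2/3})$ comes from balancing the two terms in $\log\Lambda_k(n)$: a fixed cost for each of the $n$ steps, and the spread of the random walk. We have not optimised its coefficient. A version of Lemma \ref{finite} which lost only a power of $\log J$ would be the natural step towards a bound $At^{3/20}(\log t)^B$, and towards improving on \eqref{py} at smaller heights.

\end{document}
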